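# Effective bounds for the convergence of Thurston's iteration for rational maps

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $f$ be a postcritically finite rational map of degree $d$ with $n$ postcritical points and hyperbolic orbifold. We prove that Thurston's pullback map contracts Teichmüller space towards its fixed point on a time scale of at most $\exp(Cd^2n^2)$ steps, with $C$ an absolute constant. The proof combines bounds on closed geodesics with a count of poles of quadratic differentials along coverings of a suitable subsurface. By perturbing a Lattès map, we show that exponentially many steps can be necessary, already in degree 2.

*Mathematics Subject Classification (2020):* 37F34, 37F20, 30F60.

## 1. Introduction and statement of results

Let $f$ be a rational map of degree $d\ge2$ on the Riemann sphere $\hat{\mathbf C}$. Its *postcritical set* is
$$P=\{f^j(x)\mid j\ge1,\ x\text{ a critical point of }f\}.$$
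We assume that $P$ is finite, of cardinality $n\ge4$. For $p\in P$, let $\nu(p)$ be the least common multiple, possibly infinite, of the local degrees of the iterates $f^j$ at the points of $f^{-j}(p)$. The map $f$ has *hyperbolic orbifold* if
$$\sum_{p\in P}\bigl(1-1/\nu(p)\bigr)>2.$$
This condition is automatic for $n\ge5$. For $n=4$ it excludes only Lattès maps.

Let $\mathcal T$ be the Teichmüller space of $\hat{\mathbf C}\setminus P$, with its Teichmüller metric $d_{\mathcal T}$. Let $\tau_*\in\mathcal T$ be the class of the standard complex structure. Pulling back complex structures by $f$ defines *Thurston's pullback map*
$$\sigma\colon\mathcal T\to\mathcal T.$$
It fixes $\tau_*$ and depends only on the combinatorial class of $f$. If $f$ has hyperbolic orbifold, every orbit of $\sigma$ converges to $\tau_*$; see Douady and Hubbard [7]. Iterating $\sigma$ therefore recovers $f$ from its combinatorics. The spider algorithm of Hubbard and Schleicher [9] is a well-known instance.

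Let $Q$ be the space of meromorphic quadratic differentials on $\hat{\mathbf C}$ whose poles are simple and lie in $P$, with the norm $\|q\|=\int|q|$. The *Thurston operator* is
$$f_*\colon Q\to Q,\qquad f_*q=\sum_g g^*q,$$
where $g$ runs over the local inverses of $f$. It is the transpose of the derivative of $\sigma$ at $\tau_*$.

The convergence proof in [7] rests on the strict inequality $\|f_*^2\|<1$ and on compactness, and it gives no rate. Our aim is to determine how slow the convergence can be in terms of $d$ and $n$. The worst case turns out to be singly exponential.

**Theorem 1.1** (corollary of Theorems 4.3 and 5.2). *There are absolute constants $C,c>0$ with the following properties.*

*(a) Let $f$ be a rational map of degree $d$ with $n\ge4$ postcritical points and hyperbolic orbifold. For all $\tau\in\mathcal T$ and $\epsilon\in(0,1/2)$, we have*
$$d_{\mathcal T}(\sigma^k\tau,\tau_*)\le\epsilon\quad\text{whenever}\quad k\ge\exp(Cd^2n^2)\bigl(d_{\mathcal T}(\tau,\tau_*)+\log(1/\epsilon)\bigr).$$

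*(b) For every sufficiently large $N$, there are such a map $f$, with $d=2$ and $n\le N$, and a point $\tau\in\mathcal T$ such that*
$$d_{\mathcal T}(\sigma^k\tau,\tau_*)>\tfrac12\,d_{\mathcal T}(\tau,\tau_*)\quad\text{for all }k\le c\,2^{N/4}.$$

In particular, no bound polynomial in $n$ holds for rational maps of fixed degree. We do not know whether $n^2$ can be replaced by $n$ in (a).

The paper is arranged as follows. Section 2 contains some topological facts and two estimates for closed geodesics. In Section 3, we assume that a high power of $f_*$ almost preserves the norm of a differential. We deduce exact relations between numbers of poles on the coverings of a certain subsurface. In Section 4, we show that these relations are impossible when the orbifold is hyperbolic. This bounds the powers of $f_*$ and the eigenvalues of $f_*$. The same section contains the examples for (b). In Section 5, we pass from the tangent space at $\tau_*$ to all of $\mathcal T$, and we obtain a stopping criterion for the iteration. The estimates on hyperbolic surfaces that we use are in an appendix.

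We know of no earlier explicit bound of the kind in (a). Bonnot, Braverman and Yampolsky [3] proved that equivalence to a rational map is decidable. Buff, Epstein and Koch [4] studied the eigenvalues of $f_*$, and showed that they lie in the annulus $1/(4d)<|\lambda|<1$ for unicritical polynomials with periodic critical point. For combinatorial analogues of $\sigma$ attached to a fixed polynomial, see Belk, Lanier, Margalit and Winarski [2] and Wang and Zhang [13].

Several ingredients of the proof have classical sources. The count of poles and the linear inequality for short geodesics go back to [7]. There, poles are counted when there is no cancellation at all in the sum defining $f_*q$. Here some cancellation is allowed, and poles may form extremely tight clusters, so we count clusters on a subsurface adapted to $q$. Near-absence of cancellation was exploited for Poincaré series by McMullen [10] and by Barrett and Diller [1]. The construction in §3.1 is close in spirit to Rafi's thick-thin decomposition [12]. Postcritically finite perturbations of Lattès maps were studied by Buff and Gauthier [5].

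## 2. Tools

### 2.1. Conventions

Except in §4.3, we fix a map $f$ as in Theorem 1.1(a). The letters $C$ and $c$ denote positive absolute constants that may change from line to line. We put
$$L=C_0d^2n^2,$$
where $C_0$ is a sufficiently large absolute constant. The other constants do not depend on $C_0$ unless they appear in a final bound expressed in $d$ and $n$.

We write $X=\hat{\mathbf C}\setminus P$ and $X'=f^{-1}(X)$. The set $f^{-1}(P)$ contains $P$. Its cardinality lies between $dn-(2d-2)$ and $dn$, so it is strictly larger than $P$.

The hyperbolic metric of a surface $Z$, of curvature $-1$, is denoted by $\rho_Z$. The covering $f\colon X'\to X$ is a local isometry, and $\rho_{X'}\ge\rho_X$ on $X'$. A simple closed curve $\gamma\subset X$ is *essential* if each of its sides contains at least two points of $P$. We then write $l(\gamma)$ for the length of the geodesic of $X$ homotopic to it.

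The map $\sigma$ is holomorphic and does not increase $d_{\mathcal T}$. The tangent space at $\tau_*$, with the Teichmüller norm, is the dual of $Q$; see [7, §§2–3]. By the triangle inequality, $\|f_*q\|\le\|q\|$ for every integrable meromorphic quadratic differential $q$.

### 2.2. Holes and their indices

By a *domain* we mean a compact connected subsurface $Y\subset\hat{\mathbf C}$ with non-empty smooth boundary. The components of its complement are open discs, which we call its *holes*.

Let $q\ne0$ be a meromorphic quadratic differential. Let $\Delta$ be a disc whose smooth boundary contains no zero or pole of $q$. The *index* of $\Delta$ is
$$a_q(\Delta)=2+\sum_{p\in\Delta}\operatorname{ord}_pq .$$
By the argument principle and the theorem of turning tangents, this is the winding number around $0$ of the function obtained by evaluating $q$ on the tangent vector of the positively oriented curve $\partial\Delta$.

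The divisor of $q$ has degree $-4$. Hence, if $q$ has no zeros or poles on a domain $Y$, then
$$\sum_{\Delta\text{ hole of }Y}\bigl(2-a_q(\Delta)\bigr)=4.\tag{2.1}$$
Suppose that all these indices are positive. Then at least four holes have index 1, and if exactly four do, all the others have index 2. If $q\in Q$, every hole of index 1 contains a pole, and therefore a point of $P$.

The critical values of every iterate of $f$ lie in $P$. The classification of coverings of a punctured disc therefore gives the following fact.

**Lemma 2.1.** *Let $\Delta$ be a disc with smooth boundary in $X$ that contains at most one point of $P$. For every $j\ge1$, the components of $f^{-j}(\Delta)$ are discs with disjoint closures. Each contains at most one point of $f^{-j}(P)$, and hence at most one point of $P$.*

**Lemma 2.2.** *The map $f^{n+1}$ has more than four critical values or has a local degree greater than 2.*

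*Proof.* Suppose not. The set of critical values of $f^{n+1}$ is $P$, so $n=4$. Every critical point $x$ of $f$ has local degree 2. If its forward orbit met a critical point again, it would do so within $n$ steps, and $f^{n+1}$ would have local degree at least 4 at $x$. So all iterates of $f$ have local degrees at most 2. Thus $\nu=2$ on $P$, and the orbifold is not hyperbolic. □

### 2.3. The systole

Let $\Gamma$ be a set of disjoint, pairwise non-homotopic essential curves in $X$. Its *Thurston matrix* $A$ is defined by
$$A_{\gamma\gamma'}=\sum_\alpha\frac1{\deg(f\colon\alpha\to\gamma')}\qquad(\gamma,\gamma'\in\Gamma),$$
where $\alpha$ runs over the components of $f^{-1}(\gamma')$ homotopic to $\gamma$ in $X$. We use two known results.

1. Because $f$ has hyperbolic orbifold, the spectral radius of $A$ is less than 1 for every such $\Gamma$; see McMullen [11, Theorem B.4].
2. Suppose $X'$ is obtained from $X$ by deleting $p$ points, and let $\gamma$ be a simple closed geodesic of $X$. Let $l_1,\dots,l_s$ be the lengths of the closed geodesics of $X'$ that are shorter than 1 and homotopic to $\gamma$ in $X$. Then, by [7, Theorem 7.1],
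$$\frac1{l(\gamma)}\le\sum_i\frac1{l_i}+\frac2\pi+p+1 .$$

**Lemma 2.3.** *Every closed geodesic of $X$ has length at least $e^{-Cdn}$.*

*Proof.* Let $\Gamma$ be the set of primitive closed geodesics of length less than 1, which we may assume non-empty. By Lemma A.1, they are simple and disjoint, and there are fewer than $n$ of them. Let $x$ be the vector $(1/l(\gamma))_{\gamma\in\Gamma}$.

A primitive closed geodesic of $X'$ shorter than 1 is a component $\alpha$ of $f^{-1}(\gamma')$ for some $\gamma'\in\Gamma$. Its length is $\deg(f|_\alpha)\,l(\gamma')$. Since $p\le dn-4$, the second result above gives the coordinatewise inequality
$$x\le Ax+dn\,\mathbf 1.$$
By the first result, $(I-A)^{-1}=\sum_jA^j$ exists and has non-negative entries. Hence $x\le dn\,(I-A)^{-1}\mathbf 1$.

The degrees of the components of $f^{-1}(\gamma')$ add up to $d$, so their product is at most $2^d$. Thus each column of $I-A$ has a common denominator at most $2^d$, and $|\det(I-A)|\ge2^{-dn}$. The absolute values of the entries of each column add up to at most $1+d$, so all cofactors are at most $(1+d)^n$ in absolute value. By Cramer's rule, the coordinates of $x$ are at most $dn^22^{dn}(1+d)^n$. □

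### 2.4. Lifting curves with degree one

**Lemma 2.4.** *Let $\gamma$ be an essential curve in $X$. Let $\tilde\gamma$ be a component of $f^{-1}(\gamma)$ that is essential in $X$ and maps to $\gamma$ with degree 1. Then*
$$l(\tilde\gamma)\le(1+e^{-L})^{-1}\,l(\gamma).$$

*Proof.* By lifting an isotopy, we may assume that $\gamma$ is a geodesic. Then $\tilde\gamma$ is a simple closed geodesic of $X'$ of length $l(\gamma)$.

The surface $X'$ has at most $dn$ punctures. It covers $X$, so its closed geodesics have length at least $e^{-Cdn}$. By Lemma A.1, the complement in $X'$ of its thin cusp neighbourhoods contains $\tilde\gamma$ and has diameter at most $Cd^2n^2$.

Choose $y\in f^{-1}(P)\setminus P$. The cusp neighbourhood of $y$ in $X'$ bounded by the horocycle of length 2 becomes a disc in $X$ when $y$ is added. By the Schwarz lemma, the horocycle of length $1/2$ lies within distance 1 of $y$ in $X$. So every point of $\tilde\gamma$ lies within distance $Cd^2n^2$ of $y$ in $X$. Lemma A.4 now gives $\rho_{X'}\ge(1+e^{-L})\rho_X$ along $\tilde\gamma$. □

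## 3. An approximate invariance property of quadratic differentials

If $\|f_*^kq\|=\|q\|$, then $q$ is a positive multiple of $(f^k)^*f_*^kq$, and the poles of the two differentials can be compared. When the norms are only close, such a comparison fails wherever $|q|$ is tiny. We will show that it survives for the indices of the holes of a well-chosen domain.

### 3.1. A domain adapted to a quadratic differential

**Proposition 3.1.** *Let $q\in Q$ with $1/2\le\|q\|\le1$, and let $Z$ be the complement in $X$ of the zeros of $q$. There is a domain $Y\subset Z$ with the following properties, where lengths and balls refer to $\rho_Z$.*

*(a) Every hole $\Delta$ of $Y$ satisfies $a_q(\Delta)\ge1$.*

*(b) Every boundary curve of $Y$ has length $1/2$.*

*(c) Any two points of $Y$ are joined by a path in $Y$ of length at most $L$.*

*(d) For every $w\in Y$, the ball of radius $e^{-L}$ around $w$ is embedded in $Z$, and $|q|\ge e^{-L}\rho_Z^2$ on it.*

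*Proof.* The surface $Z$ has at most $2n$ punctures. We decompose it into thick pieces, collars and cusp neighbourhoods as in Lemma A.1. Put
$$u=\log\bigl(|q|/\rho_Z^2\bigr),$$
and let $U$ be the maximum of $u$ over the thick pieces. By Lemma A.2, we have $U\le C$.

Consider a collar whose two sides have index 0. Each side contains at least two poles of $q$, so the core curve is essential in $X$. Since $\rho_Z\ge\rho_X$, Lemma 2.3 shows that the core has length at least $e^{-Cdn}$.

We first bound $U$ from below. The thick pieces contribute at most $Cne^U$ to $\|q\|$. On a cusp neighbourhood, $q=R(\zeta)(d\zeta/\zeta)^2$ with $R(0)=0$, so its contribution is at most $Ce^U$ by the Schwarz lemma. By Lemma A.3, a collar of non-zero index contributes at most $e^{U+Cn}$. By the same lemma and the previous paragraph, a collar of index 0 contributes at most $e^{U+Cdn}$. As $\|q\|\ge1/2$, we get
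$$U\ge-Cdn .$$

The thick pieces and collars are the vertices and edges of a tree. We root it at a piece on which $u$ attains the value $U$. Call a collar *passable* if its side facing away from the root has index at most 0. Let $Y$ be the union of the pieces and collars that can be reached from the root by crossing only passable collars.

A hole of $Y$ is either a cusp neighbourhood together with its puncture, or lies beyond the near boundary of a collar that is not passable. In both cases its index is positive. This proves (a) and (b).

On the thick pieces we have $|\nabla u|\le Cn$, and their diameters add up to at most $Cn$. By Lemma A.3, crossing a passable collar away from the root lowers $u$ by at most $Cn$. Inside such a collar, $u$ is at least its minimum on the boundary minus $Cn$. It follows that
$$u\ge U-Cn^2\ge-C(dn+n^2)\quad\text{on }Y.\tag{3.1}$$

Now take a collar in $Y$ whose far side has negative index, and let $l\le1/4$ be the length of its core. Crossing it raises $u$ by at least $1/l-Cn$. By (3.1) and $U\le C$, we have $1/l\le C(dn+n^2)$.

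Thus every collar in $Y$ has core length at least $e^{-Cdn}$. So $Y$ has diameter at most $Cdn^2$, which proves (c). Moreover, the injectivity radius of $Z$ is at least $e^{-Cdn}$ on $Y$. Together with (3.1) and the gradient bound of Lemma A.2, this gives (d). □

### 3.2. The indices of lifted holes

We put
$$K=\lfloor e^{3L}\rfloor,\qquad\theta=e^{-6L}.$$
From here to the end of §4.2, we suppose that there exists $q\in Q$ with
$$\|q\|=1\quad\text{and}\quad\|f_*^Kq\|\ge1-e^{-40L}.\tag{3.2}$$
This will lead to a contradiction.

For $0\le k\le K$, we write
$$q_k=f_*^{K-k}q,\qquad h_k=\frac{q_k}{(f^k)^*q_0}.$$
Let $Y\subset Z$ be given by Proposition 3.1 applied to $q_0$. The function $h_k$ is holomorphic on $f^{-k}(Z)$. We have $h_0=1$ and
$$h_k(x)=\sum_{f(y)=x}h_{k+1}(y).\tag{3.3}$$

A *lift of level $k$* is a component of $f^{-k}(Y)$. Its *degree* is its degree over $Y$, and the indices of its holes are taken with respect to $q_k$. We give it the metric $(f^k)^*\rho_Z$, which is at least $\rho_X$.

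Fix $w_0\in Y$. By Proposition 3.1(c), the group $\pi_1(Y,w_0)$ is generated by loops of length at most $3L$. In a lift, any two points over $w_0$ are therefore connected by a chain of such points in which consecutive ones are at distance at most $3L$. In particular, a lift of degree $\delta$ has diameter at most $3L\delta$.

**Lemma 3.2.** *Let $0\le k\le K$. For all $w\in Y$, we have*
$$\sum_{f^k(x)=w}|h_k(x)|-1=\sum_{f^k(x)=w}\bigl(|h_k(x)|-\operatorname{Re}h_k(x)\bigr)\le e^{-37L}.$$
*Furthermore, $|\nabla h_k|\le e^{-17L}$ on $f^{-k}(Y)$.*

*Proof.* The equality follows from (3.3). Denote its two sides by $\psi(w)$. The function $\psi$ is non-negative and subharmonic on $Z$, and
$$\int_Z\psi\,|q_0|=\|q_k\|-\|q_0\|\le e^{-40L}.$$
Let $B$ be the ball in Proposition 3.1(d). The mean of $\psi$ over $B$ is at most $e^{-37L}$, and hence so is $\psi(w)$.

Let $h$ be the composition of $h_k$ with a branch of $f^{-k}$ on $B$. Then $|h|\le1+\psi$ and
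$$(\operatorname{Im}h)^2\le2|h|\bigl(|h|-\operatorname{Re}h\bigr)\le2(1+\psi)\psi .$$
By the Cauchy–Schwarz inequality, the mean of $|\operatorname{Im}h|$ over $B$ is at most $2e^{-37L/2}$. The gradient estimate for harmonic functions gives
$$|\nabla h(w)|\le Ce^Le^{-37L/2}\le e^{-17L}.$$
□

We call a point $x\in f^{-k}(w_0)$ *heavy* if $|h_k(x)|\ge\theta$. We call a lift of level $k$ *good* if it contains a point $x$ over $w_0$ with $|h_k(x)|\ge\theta/2$.

Let $x$ be a heavy point of level $k$, let $j\le k$, and put $x'=f^{k-j}(x)$. By (3.3) and Lemma 3.2,
$$1\le|h_j(x')|+\sum_{y\in f^{-k}(w_0),\ y\ne x}|h_k(y)|\le|h_j(x')|+1+e^{-37L}-\theta .$$
Therefore *the lift containing a heavy point is good, and so are its images at all lower levels.*

**Theorem 3.3.** *Let $\tilde Y$ be a good lift of level $k$. Then $q_k$ has no zeros or poles on $\tilde Y$. If $\tilde\Delta$ is a hole of $\tilde Y$ whose boundary covers the boundary of the hole $\Delta$ of $Y$ with degree $m$, then*
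$$a_{q_k}(\tilde\Delta)=m\,a_{q_0}(\Delta).$$

*Proof.* Let $x\in\tilde Y$ be a point over $w_0$ with $|h_k(x)|\ge\theta/2$. By Lemma 3.2, we have $|h_k|\ge\theta/4$ at all points of $\tilde Y$ within distance $e^{7L}$ of $x$.

Suppose $\tilde Y$ had degree greater than $8/\theta$. Then more than $8/\theta$ points over $w_0$ would lie within distance $24L/\theta\le e^{7L}$ of $x$. The values of $|h_k|$ at these points would add up to more than 2, contradicting Lemma 3.2.

So the degree is at most $8/\theta$, and $\tilde Y$ has diameter at most $e^{7L}$. Hence $|h_k|\ge\theta/4$ on all of $\tilde Y$. Lemma 3.2 then gives
$$\operatorname{Re}h_k>0\quad\text{on }\tilde Y.$$
Thus $q_k=h_k\,(f^k)^*q_0$ has no zeros or poles on $\tilde Y$, and $h_k$ has winding number 0 along $\partial\tilde\Delta$. The formula follows from the description of the index as a winding number. □

**Corollary 3.4.** *(a) Every good lift has at least four holes of index 1.*

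*(b) There are at most $n$ good lifts of each level.*

*(c) Let $Y_k$ and $Y_j=f^{k-j}(Y_k)$ be good lifts, and suppose that $Y_k\to Y_j$ has degree at least $n$. Then $Y_j$ has exactly four holes of index 1, and all its other holes have index 2.*

*Proof.* All indices are positive by Theorem 3.3, so (a) follows from (2.1).

For (b), note that the good lifts of a given level are disjoint, and that each separates $P$ into at least four non-empty parts. Consider the tree dual to their boundary curves. In the subtree spanned by the regions containing points of $P$, each good lift is a vertex of valence at least 4. This subtree has at most $n$ leaves, so it has at most $n$ such vertices.

For (c), let $\delta$ be the degree, and let $N_1$ be the number of holes of index 1 of $Y_j$. Coning off the boundary curves gives a branched covering of spheres, with total ramification $2\delta-2$. If the ramification over a hole is $r$, then at least $\delta-2r$ boundary curves cover its boundary with degree 1. By Theorem 3.3, the domain $Y_k$ therefore has at least
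$$\delta N_1-2(2\delta-2)=\delta(N_1-4)+4$$
holes of index 1. Each contains a point of $P$, so this number is at most $n$. Since $\delta\ge n$, we get $N_1=4$, and we conclude using (2.1). □

## 4. Effective bounds

### 4.1. A lift of large degree

We put
$$D=nd^{3n+1}\le e^L.$$

**Proposition 4.1.** *Under the assumption (3.2), some lift of level at most $K$ contains a heavy point and has degree greater than $D$.*

*Proof.* Suppose not. By Corollary 3.4(b), there are at most $nD$ heavy points of each level. Let $W_k$ be the sum of $|h_k(x)|$ over the heavy points $x$ of level $k$. By (3.3),
$$W_k\le W_{k+1}+d\cdot nD\cdot\theta\le W_{k+1}+e^{-4L}.$$
Since $W_0=1$ and $K\le e^{3L}$, we have $W_K>0$. So there is a heavy point of level $K$, and hence a chain of good lifts
$$Y_K\xrightarrow{f}Y_{K-1}\xrightarrow{f}\cdots\xrightarrow{f}Y_0=Y$$
of total degree at most $D$.

At most $\log_2D\le2L$ of these maps have degree greater than 1. Hence there are $j$ and $J\ge e^{2L}$ such that $Y_{j+J}\to Y_j$ is a homeomorphism.

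Choose two holes of $Y_j$ of index 1, and join them by a shortest arc in $Y_j$. A curve running close to this arc and to the two boundary curves is a simple closed curve $\gamma\subset Y_j$ that separates these two holes from all the others. Its length is at most $CLD\le e^{2L}$.

By Corollary 3.4(a), each side of $\gamma$ contains at least two holes of index 1. By Theorem 3.3, the same holds for the lift of $\gamma$ to $Y_{j+i}$, for each $i\le J$. All these curves are therefore essential in $X$. Lemmas 2.3 and 2.4 give
$$e^{-L}\le(1+e^{-L})^{-J}e^{2L}.$$
This implies $J\le6Le^L<e^{2L}$, a contradiction. □

### 4.2. Bounds on $f_*$

**Theorem 4.2.** *Let $f$ be a rational map of degree $d$ with $n\ge4$ postcritical points and hyperbolic orbifold. Put $T=\exp(43C_0d^2n^2)$. Then*
$$\|f_*^k\|\le2\exp(-k/T)\quad\text{for all }k\ge0.$$
*In particular, every eigenvalue $\lambda$ of $f_*$ on $Q$ satisfies $|\lambda|\le\exp(-1/T)$.*

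*Proof.* We first show that (3.2) is impossible. Suppose it holds. Proposition 4.1 gives a chain of good lifts
$$Y_k\to Y_{k-1}\to\cdots\to Y_0=Y$$
of total degree greater than $D$. Each map has degree at most $d$. Hence $k>3n+1$, and $Y_k\to Y_j$ has degree at least $n$ for all $j\le3n+1$. By Corollary 3.4(c), each of $Y_0,\dots,Y_{3n+1}$ has exactly four holes of index 1, and all its other holes have index 2. We distinguish two cases.

*Case 1: some hole $\Delta_{2n}$ of $Y_{2n}$ contains at least two points of $P$.* For $j=2n,\dots,1$, let $\Delta_{j-1}$ be the hole of $Y_{j-1}$ bounded by $f(\partial\Delta_j)$.

If $\Delta_{j-1}$ contained at most one point of $P$, then Lemma 2.1 would show that $\Delta_j$ is a component of $f^{-1}(\Delta_{j-1})$ and contains at most one point of $P$. So every $\Delta_j$ contains at least two points of $P$. Its complement contains at least three holes of index 1. Hence all the curves $\partial\Delta_j$ are essential.

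By Theorem 3.3, the degree of $\partial\Delta_j\to\partial\Delta_0$ is the quotient of the two indices, so it is at most 2. By Proposition 3.1(b), we have $l(\partial\Delta_j)\le1$ for all $j$.

At most one of the $2n$ maps $\partial\Delta_j\to\partial\Delta_{j-1}$ has degree 2, so $n$ consecutive ones have degree 1. By Lemma 2.4, the corresponding $n+1$ curves have distinct geodesic lengths. But $X$ has at most $n-3$ simple closed geodesics of length at most 1. This is a contradiction.

*Case 2: every hole of $Y_{2n}$ contains at most one point of $P$.* By Lemma 2.1, the complement of $f^{-(n+1)}(Y_{2n})$ is a union of discs with disjoint closures. So $f^{-(n+1)}(Y_{2n})$ is connected, and it equals $Y_{3n+1}$.

Each hole $\tilde\Delta$ of $Y_{3n+1}$ is thus mapped by $f^{n+1}$ onto a hole $\Delta$ of $Y_{2n}$. By Theorem 3.3, the degree is the quotient of their indices. It is therefore 1 if $\Delta$ has index 2, and at most 2 if $\Delta$ has index 1.

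It follows that all local degrees of $f^{n+1}$ are at most 2. Its critical values are points of $P$ lying in the four holes of index 1, so there are at most four of them. This contradicts Lemma 2.2.

We have proved that $\|f_*^K\|\le1-e^{-40L}$. Since $\|f_*\|\le1$ and $Ke^{40L}\le T$, we obtain
$$\|f_*^k\|\le(1-e^{-40L})^{\lfloor k/K\rfloor}\le2\exp(-k/T).$$
□

### 4.3. Example: quadratic maps near a Lattès map

Consider the family
$$f_t(z)=t\,(z+1/z),$$
whose critical points are $\pm1$. The point $\infty$ is fixed, with multiplier $1/t$. For $t_0=i/2$, the critical orbits are
$$\pm1\mapsto\pm i\mapsto0\mapsto\infty\mapsto\infty .$$
Put
$$\omega=\frac{dz^2}{z(z^2+1)}.$$
A direct computation gives $f_{t_0}^*\omega=-2i\,\omega$, and hence $(f_{t_0})_*\omega=i\omega$.

**Theorem 4.3.** *For every sufficiently large $N$, there is a map $f=f_t$ with hyperbolic orbifold and between 4 and $N$ postcritical points such that*
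$$\|f_*^k\|\ge1-Ck\,2^{-N/4}\quad\text{for all }k\ge1.$$

*Proof.* We find the parameter by the standard rescaling argument at a repelling fixed point. Write
$$v=f_t(1)=2t,\qquad w=f_t(v)=2t^2+\tfrac12,\qquad b=f_t(w).$$
Both $w$ and $1/b$ have a simple zero at $t=t_0$.

For $t$ near $t_0$, let $\Phi_t\colon\mathbf C\to\hat{\mathbf C}$ be the Poincaré function at $\infty$. It depends holomorphically on $t$ and is determined by
$$\Phi_t(\zeta/t)=f_t(\Phi_t(\zeta)),\qquad1/\Phi_t(\zeta)=\zeta+O(\zeta^2).$$
We can write $b=\Phi_t(\xi(t))$, where $\xi$ is holomorphic, $\xi(t_0)=0$ and $\kappa=\xi'(t_0)\ne0$. Substituting $t=t_0+t_0^ms$, we find
$$f_t^m(b)=\Phi_t\bigl(t^{-m}\xi(t)\bigr)\longrightarrow\Phi_{t_0}(\kappa s)\quad\text{as }m\to\infty,$$
locally uniformly in $s\in\mathbf C$.

The set of values omitted by $\Phi_{t_0}$ is backward invariant, and it is finite by Picard's theorem. It is therefore empty, as $f_{t_0}$ has no periodic critical point. By Hurwitz's theorem, for all large $m$ there is a parameter $t$ with
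$$\eta:=|t-t_0|\le C2^{-m}\quad\text{and}\quad f_t^m(b)=1.$$

Let $f=f_t$. The critical point 1 is periodic, with period at most $m+3$. So is $-1$, because $f$ is odd. Thus $n\le2m+6$. The points $v,-v,w,b$ lie in $P$, and they are within spherical distance $C\eta$ of $i,-i,0,\infty$. So $n\ge4$. As $\nu=\infty$ on $P$, the orbifold is hyperbolic.

Consider the differentials
$$q=\frac{dz^2}{(z^2-v^2)(z-w)(1-z/b)}\in Q\qquad\text{and}\qquad\omega'=\frac{r\,dz^2}{z(z^2+r^2)},\quad r=t/t_0 .$$
Since $f=r\,f_{t_0}$, we have $f_*\omega=i\omega'$.

In a fixed Möbius coordinate in which the poles of $\omega$ are finite, each of $q$, $\omega'$ and $\omega$ has the form $\alpha\,dz^2/\prod_{j=1}^4(z-x_j)$. Their parameters $\alpha$ and $x_j$ differ by $O(\eta)$. Over a fixed bounded set, the integral of $|(z-x)^{-1}-(z-y)^{-1}|$ is $O(|x-y|^{1/2})$. Hence
$$\|q-\omega\|\le C\eta^{1/2}\quad\text{and}\quad\|f_*\omega-i\omega\|\le C\eta^{1/2}.$$
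The operator $f_*$ does not increase norms, so $\|f_*^k\omega-i^k\omega\|\le Ck\eta^{1/2}$. Therefore
$$\|f_*^kq\|\ge\|q\|-Ck\,2^{-m/2}.$$
Since $\|q\|\ge c$, the theorem follows on taking $m=\lfloor N/2\rfloor-3$. □

## 5. Extension to the whole of Teichmüller space

Theorem 4.2 concerns only the derivative of $\sigma$ at $\tau_*$. To use it elsewhere, we need a Schwarz lemma whose constants do not depend on the dimension of $\mathcal T$.

We use the Bers embedding $\beta$ of $\mathcal T$ based at $\tau_*$. It is a holomorphic injection into a normed space with $\beta(\tau_*)=0$. By the theorems of Nehari and Ahlfors–Weill (see Hubbard [8, Chapter 6]), we have
$$\|\beta(\tau)\|\le6\ \text{ for all }\tau,\qquad d_{\mathcal T}(\tau,\tau_*)\le\operatorname{artanh}\bigl(\|\beta(\tau)\|/2\bigr)\ \text{ if }\|\beta(\tau)\|<2 .$$

**Lemma 5.1.** *Let $S\colon\mathcal T\to\mathcal T$ be a holomorphic map fixing $\tau_*$, whose derivative at $\tau_*$ has norm at most $1/24$. For every $\tau$ at distance $R$ from $\tau_*$, we have*
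$$d_{\mathcal T}(S\tau,\tau_*)\le\max\{R/2,\ R-1/20\}.$$

*Proof.* Suppose first that $R\le1/10$, and put $r=\tanh R$. Let $\iota$ be a Teichmüller disc with $\iota(0)=\tau_*$ and $\iota(r)=\tau$. Put $\phi=\beta\circ S\circ\iota$.

Applying the Schwarz lemma along Teichmüller discs shows that the derivative of $\beta$ at $\tau_*$ has norm at most 6. Hence $\|\phi'(0)\|\le1/4$. The function $\phi(z)-z\phi'(0)$ is bounded by 7 on the unit disc and vanishes to second order at 0. So
$$\|\phi(r)\|\le r/4+7r^2\le r,$$
and $d_{\mathcal T}(S\tau,\tau_*)\le\operatorname{artanh}(r/2)\le R/2$.

If $R>1/10$, we apply this to the point at distance $1/10$ from $\tau_*$ on the geodesic to $\tau$. Since holomorphic self-maps of $\mathcal T$ do not increase $d_{\mathcal T}$, the triangle inequality gives the bound $R-1/20$. □

**Theorem 5.2.** *Let $f$ and $T$ be as in Theorem 4.2, and put $m=\lceil4T\rceil$. Let $\tau\in\mathcal T$ and $R=d_{\mathcal T}(\tau,\tau_*)$.*

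*(a) For $\epsilon\in(0,1)$, we have $d_{\mathcal T}(\sigma^k\tau,\tau_*)\le\epsilon$ whenever*
$$k\ge m\bigl(20R+\log_2(1/\epsilon)+2\bigr).$$

*(b) If $d_{\mathcal T}(\tau,\sigma\tau)<1/(20m)$, then $R\le2m\,d_{\mathcal T}(\tau,\sigma\tau)$.*

*Proof.* We have $\|f_*^m\|\le2e^{-4}\le1/24$, so Lemma 5.1 applies to $S=\sigma^m$. After $\lceil20R\rceil$ applications of $S$, the distance to $\tau_*$ is at most $1/10$. Each further application at least halves it. This proves (a).

For (b), the lemma and the triangle inequality give
$$\min\{R/2,\ 1/20\}\le R-d_{\mathcal T}(\sigma^m\tau,\tau_*)\le d_{\mathcal T}(\tau,\sigma^m\tau)\le m\,d_{\mathcal T}(\tau,\sigma\tau).$$
The right-hand side is less than $1/20$, so the minimum equals $R/2$. □

*Remark.* Part (b) is a stopping criterion. It bounds the error in terms of $d$, $n$ and the size of one step, without reference to the unknown point $\tau_*$.

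*Proof of Theorem 1.1.* Part (a) follows from Theorem 5.2(a).

For (b), take $f$ as in Theorem 4.3, and let $k_0=\lfloor c\,2^{N/4}\rfloor$. For $c$ small enough, the derivative of $\sigma^{k_0}$ at $\tau_*$ has norm greater than $1/2$. So the required inequality holds for $k=k_0$ and some $\tau$ close to $\tau_*$. It then holds for all $k\le k_0$, because $\sigma$ does not increase distances. □

## Appendix: Bounds on hyperbolic surfaces

Let $Z=\hat{\mathbf C}\setminus\Sigma$, where $3\le|\Sigma|\le N$. The *thin parts* of $Z$ are of two kinds.

- For each puncture, we take the cusp neighbourhood bounded by the horocycle of length $1/2$.
- For each simple closed geodesic of length $l<1/2$, we take the collar bounded by the two equidistant curves of length $1/2$.

The *thick pieces* are the closures of the components of the rest of $Z$. The following facts are standard consequences of the collar theorem and of the formula $\operatorname{area}(Z)=2\pi(|\Sigma|-2)$; see Buser [6, Chapter 4].

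**Lemma A.1.** *(a) The primitive closed geodesics of length at most 1 are simple and disjoint, and there are at most $N-3$ of them. The thin parts are disjoint. Each puncture has an embedded cusp neighbourhood, bounded by a horocycle of length 2, that no simple closed geodesic meets.*

*(b) On the thick pieces, the injectivity radius of $Z$ is at least $c$. Their diameters, for their own path metrics, add up to at most $CN$.*

*(c) A collar with core length $l$ has diameter at most $C\log(1/l)$, and the injectivity radius on it is at least $l/2$. It is conformally an annulus $r_1\le|\zeta|\le r_2$ with*
$$\log(r_2/r_1)=(4\pi/l)\arccos(2l).$$
*Its metric is $(y/2\pi)\,|d\zeta/\zeta|$, where $y\le1/2$ is the length of the circle through $\zeta$.*

In particular, $\log(r_2/r_1)$ is at most $2\pi^2/l$, and it is at least $1/l$ when $l\le1/4$.

In the next two lemmas, $q\ne0$ is a meromorphic quadratic differential with at most $n$ poles, all simple. We assume that all its zeros and poles lie in $\Sigma$, and we put $u=\log(|q|/\rho_Z^2)$.

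**Lemma A.2.** *If the injectivity radius at $w\in Z$ is at least $s$, with $s\le1$, then*
$$e^{u(w)}\le C\|q\|/s^2\quad\text{and}\quad|\nabla u(w)|\le Cn/s .$$

*Proof.* The first bound is the mean value inequality.

For the second, assume $\infty\in\Sigma$ and write $q=R\,dz^2$. The rational function $R$ has at most $2n$ finite zeros and poles, so $|R'/R|\le2n/\operatorname{dist}(\cdot,\Sigma)$ for the Euclidean distance.

Let $\pi$ be a universal covering of $Z$ by the unit disc with $\pi(0)=w$. It is univalent on the disc of radius $r=\tanh(s/2)$. The theorems of Koebe and Bieberbach give
$$\operatorname{dist}(w,\Sigma)\ge r|\pi'(0)|/4,\qquad|\pi''(0)/\pi'(0)|\le4/r.$$
It remains to differentiate
$$u(\pi(z))=\log|R(\pi(z))|+2\log|\pi'(z)|+2\log(1-|z|^2)-\log4$$
at $z=0$. □

**Lemma A.3.** *On a collar with coordinate $\zeta$ as in Lemma A.1(c), write $q=R(\zeta)(d\zeta/\zeta)^2$. Let $a$ be the index of the side of the collar on which $|\zeta|$ is small. There is a real number $b$ such that*
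$$\bigl|\log|R(\zeta)|-a\log|\zeta|-b\bigr|\le Cn$$
*on the collar. Moreover, $u\ge\log|R|$ on the collar, and $u=\log|R|+2\log4\pi$ on its boundary.*

*Proof.* The last sentence follows from the formula for the metric.

The function $R$ has no zeros on the collar and has winding number $a$. Hence $\log|R|-a\log|\zeta|$ is the real part of a holomorphic function, and it has the same mean $b$ on both boundary circles. By Lemma A.2, its oscillation on each of these circles is at most $Cn$. The maximum principle finishes the proof. □

**Lemma A.4.** *Let $Z'\subset Z$ be a connected open subset. If $z\in Z'$ lies within $\rho_Z$-distance $R$ of a point of $Z\setminus Z'$, then*
$$\rho_{Z'}(z)\ge\bigl(1+\tfrac12e^{-2R}\bigr)\rho_Z(z).$$

*Proof.* Choose a universal covering of $Z$ by the unit disc such that $0$ lies over the given point of $Z\setminus Z'$. Then $z$ has a lift $\zeta$ with $|\zeta|\le\tanh(R/2)$. The preimage of $Z'$ is contained in the punctured disc. Comparing the hyperbolic metrics of the disc and the punctured disc gives
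$$\frac{\rho_{Z'}(z)}{\rho_Z(z)}\ge\frac{\sinh v}v\ge1+\frac{v^2}6,\qquad\text{where }v=\log\frac1{|\zeta|}\ge2e^{-R}.$$
□
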